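\documentclass[11pt]{article}
\usepackage{fullpage,times,amsmath,amssymb,amsthm}
\usepackage[colorlinks,linkcolor=blue,citecolor=blue]{hyperref}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newtheorem{definition}{Definition}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cP}{\mathcal{P}}

\begin{document}
\title{Almost Optimal Distance-Approximating Minors for General Graphs}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Given an undirected weighted graph $G$ with $k$ terminals, a weighted minor $H$ of $G$ has {\em distortion} $\alpha$ if $d_G(u,v)\le d_H(u,v)\le\alpha\cdot d_G(u,v)$ for all terminals $u,v$. Cheung, Goranci and Henzinger \cite{CGH16} asked how many non-terminals such a minor needs. For general graphs, the best upper bounds were $O(k^4)$ for distortion below $3$ and $O(k^{2+2/t})$ for distortion $2t-1$. In particular, no constant distortion was known to allow subquadratic size.

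We show that for every fixed $\alpha>1$ the answer is $k^{1+\Theta(1/\alpha)}$, and that for $1<\alpha<3$ it is $k^{2\pm o(1)}$. Our minors have distortion $(2t-1)(1+\epsilon)$ and $k^{1+1/t+o(1)}$ vertices and edges. For every fixed distortion that is not an odd integer, our bound on their total size is optimal up to a factor of $k^{o(1)}$.

The upper bound follows from a new theorem on distance preservers. Any $p$ pairs of vertices can be preserved with stretch $1+\epsilon$ by a forest together with $p\cdot(\frac{\log\log p}{\epsilon})^{O(\log\log p)}$ further edges, regardless of the size of the graph and of its weights.
\end{abstract}

\newpage
\tableofcontents
\newpage

\section{Introduction}

Distance-approximating minors are a basic form of vertex sparsification \cite{G01,KNZ14,CGH16,F18,CT24,CC25}. They replace a large graph by a small one that has nearly the same distances between a few designated vertices, and that inherits every minor-closed property of the original.

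Let $G=(V,E)$ be an undirected graph with positive edge weights, and let $T\subseteq V$ be a set of $k$ {\em terminals}. The vertices of a {\em minor} $H$ correspond to disjoint connected subsets of $V$, called {\em branch sets}, and two of them may be adjacent only if an edge of $G$ joins their branch sets. Every terminal must lie in a branch set, no two in the same one, and is identified with the corresponding vertex of $H$. The weights of $H$ may be chosen freely. We say that $H$ has {\em distortion} $\alpha$ if for all $u,v\in T$,
\[d_G(u,v)\le d_H(u,v)\le\alpha\cdot d_G(u,v)~.\]
Let $N(k,\alpha)$ be the least number such that every graph with $k$ terminals has a minor of distortion $\alpha$ with at most $N(k,\alpha)$ non-terminals. The problem of determining this tradeoff was posed in \cite{CGH16}; see also \cite[Section 7.7]{G19}.

\paragraph{No Non-Terminals.} The case $V(H)=T$ is the Steiner point removal problem of \cite{G01}. Distortion $O(\log k)$ is achievable \cite{F18}. Distortion $\Omega(\sqrt{\log k/\log\log k})$ is necessary \cite{CT24}, and this bound was recently improved in \cite{CCCZ26}. Thus constant distortion requires non-terminals.

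\paragraph{Distortion Below 3.} The union of the $\binom k2$ shortest paths between terminals yields $N(k,1)=O(k^4)$ \cite{KNZ14}. To the best of our knowledge, this is the best upper bound known for any $\alpha<3$. The lower bounds of \cite{CGH16} are $\Omega(k^2)$, $\Omega(k^{5/4})$ and $\Omega(k^{6/5})$, for distortion below $2$, $2.5$ and $3$ respectively.

\paragraph{Constant Distortion.} Taking one shortest path for each edge of a spanner of the terminal metric gives $N(k,2t-1)=O(k^{2+2/t})$ \cite{CGH16}. This approach cannot go below $k^2$, because it needs $\Omega(k)$ paths and every two of them may cross. The quadratic barrier was broken for planar emulators in \cite{CKT22}, and for minors of planar and minor-free graphs in \cite{CC25}. Both works rely on shortest-path separators, which general graphs do not have.

\subsection{Our Results}

The {\em cycle rank} $\mu(H)$ of a graph $H$ is the number of its edges outside a spanning forest. A union of $p$ shortest paths can have cycle rank $\Omega(p^2)$, as in a grid. Our main result (Theorem~\ref{thm:main}) is that for any $p$ pairs in any undirected weighted graph, some subgraph $H$ preserves their distances up to a factor of $1+\epsilon$ and has
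\[\mu(H)\le p\cdot\left(\frac{\log\log p}{\epsilon}\right)^{O(\log\log p)}~.\]
For constant $\epsilon$ and an $n$-vertex graph, this is a pairwise preserver with $n+p^{1+o(1)}$ edges. The near-exact preservers of \cite{KP22,ES23} are also almost linear in $p$, but their size bounds contain a term that is superlinear in $n$. For minors even a term of $2n$ would be too large, since it says nothing about how many vertices can be removed.

As a consequence, we get minors of distortion $(2t-1)(1+\epsilon)$ with $k^{1+1/t+o(1)}$ vertices and edges (Theorem~\ref{thm:minor}). We also prove lower bounds on the number of non-terminals (Theorem~\ref{thm:lower}). Together, these show that $N(k,\alpha)=k^{1+\Theta(1/\alpha)}$ for every fixed $\alpha>1$, and that $N(k,\alpha)=k^{2\pm o(1)}$ for $1<\alpha<3$. Table~\ref{table:results} gives the details.

When both vertices and edges are counted, our upper bound is tight up to $k^{o(1)}$ for every fixed $\alpha>1$ that is not an odd integer. When only non-terminals are counted and $\alpha\ge3$, we do not determine the constant hidden in $\Theta(1/\alpha)$.

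\begin{table}[ht]
\centering
\begin{tabular}{|l|l|l|l|}
\hline
Distortion & Previous upper bound & New upper bound & Lower bound\\ \hline
$1<\alpha<2$ & $O(k^4)$ & $k^{2+o(1)}$ & $\Omega(k^2)$ \cite{CGH16}\\ \hline
$2\le\alpha<3$ & $O(k^4)$ & $k^{2+o(1)}$ & $k^{2-o(1)}$\\ \hline
$2t-1<\alpha<2t+1$ & $O(k^{2+2/t})$ & $k^{1+1/t+o(1)}$ & $\Omega(k^{1+1/\lfloor\alpha\rfloor})$\\ \hline
\end{tabular}
\caption{Bounds on $N(k,\alpha)$ for fixed $\alpha$. The last two lower bounds are from Theorem~\ref{thm:lower}.}\label{table:results}
\end{table}

\subsection{Our Techniques}

Both of our bounds build on the work of Neiman and Shabat \cite{NS22} on hopsets and spanners. Their lower bound counts the short paths of a regular high-girth graph, and shows that one added edge serves only a small fraction of them. We apply this count to the gadget of \cite{CT24}, a high-girth graph with pendant terminals, which was analyzed there by a related covering argument. We then place copies of the gadget on a hypergraph, as in \cite{CGH16}. Our contribution here is to weight the gadget so that its hard pairs are almost the closest pairs of terminals. The hypergraph then only has to avoid cycles of up to $\lfloor\alpha\rfloor+1$ hyperedges.

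The upper bound takes more work.

\paragraph{Pivots, bunches and jumps.}
The framework of \cite{NS22}, which generalizes \cite{TZ01,TZ06}, has a set $A_i$ of centers and a radius $r_i$ for each level $i$. A shortest path is replaced by three-hop {\em jumps}: from the path to a nearby center (a {\em pivot}), to another center in the {\em bunch} of the first, and back to the path. The densities of the levels are obtained by solving a recurrence that expresses the size budget. When hops are replaced by paths of $G$, the pivot paths of a level form a forest, and by an argument of \cite{P09} its bunch paths cross each other rarely. This suffices for counting edges. It does not bound the cycle rank, since paths of different levels may cross, and even two forests can form a grid.

\paragraph{Reducing to forests.}
We build the levels from the top down, and we never add a bunch path to the subgraph. Instead we cut it into short parts, and hand these to the next level as new pairs to be preserved. The recurrence for the densities now has to ensure that few of these parts lie in any one region. If at most $M$ pairs share a region at one level, then about $M^{2/3}$ do at the next. After $O(\log\log p)$ levels, all that remains is to realize a small number of shortest-path forests, up to a small additive error. As in \cite{EP04}, each jump spans the portion of a path between its first and last dense parts.

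\paragraph{Inserting a forest.}
We show that an approximate shortest-path forest can be added to a union of $x$ short shortest paths while increasing the cycle rank by only $O(x)$. The proof is a path-buying argument in the spirit of \cite{BKMP10}. To avoid any dependence on the weights, we treat the components built at much smaller scales almost as points, an idea that goes back to \cite{KS97}.

\subsection{Organization}

Section~\ref{sec:lower} contains the lower bound. Section~\ref{sec:forests} reduces the pairs of one distance scale to forests. Section~\ref{sec:rank} combines the forests of all scales and proves the main theorem. The minors are derived in Section~\ref{sec:minors}. Throughout, $d=d_G$, and logarithms are to base $2$ unless indicated otherwise.

\section{Lower Bound for Minors}\label{sec:lower}

We construct a graph from many copies of a constant-size gadget, so that a minor of low distortion must keep a non-terminal in every copy. The gadget comes from the following lemma.

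\begin{lemma}\label{lem:gadget}
For all integers $g\ge2$ and $C\ge1$, there are an integer $\ell\ge1$ and a connected unweighted $3$-regular graph $\Gamma$ with the following property. Let $X$ be a graph on $V(\Gamma)$ with at most $3|V(\Gamma)|$ edges, each joining two vertices at $\Gamma$-distance at most $C\ell$. Then some two vertices at $\Gamma$-distance $\ell$ are not joined in $X$ by a path of at most $g$ edges.
\end{lemma}

\begin{proof}
Choose an integer $j\ge1$ with $2^j>4Cg^2j^2$, and set $\ell=gj$. There are $3$-regular graphs of arbitrarily large girth \cite{ES63}. Let $\Gamma$ be a connected one of girth greater than $(gC+1)\ell$, and let $\nu=|V(\Gamma)|$. It has $3\nu2^{\ell-1}$ directed paths with $\ell$ edges, and all of them are shortest paths. Call the $\Gamma$-shortest path between the ends of an edge of $X$ the {\em trace} of this edge.

Suppose that the ends of one of these paths $P$ are joined by at most $g$ edges of $X$. The union of $P$ and the traces of these edges has at most $(gC+1)\ell$ edges, so it is a tree. Hence the traces cover $P$, and the intersection of each with $P$ is connected. One of them therefore shares $j$ consecutive edges with $P$.

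A trace has at most $2C\ell$ directed subpaths with $j$ edges, and each extends to at most $\ell2^{\ell-j}$ directed paths with $\ell$ edges. If the lemma failed for $X$, we would get
\[3\nu\cdot2^{\ell-1}\le3\nu\cdot2C\ell\cdot\ell2^{\ell-j}~,\]
that is, $2^j\le4C\ell^2$. This contradicts the choice of $j$.
\end{proof}

Call a hypergraph {\em $g$-acyclic} if its vertex-hyperedge incidence graph has no cycle of length at most $2g$. The next lemma is known (see \cite{CGH16} for the first part and \cite{RS78,EFR86} for the second), and we include a short proof.

\begin{lemma}\label{lem:hyper}
For fixed $\nu\ge3$ and $g\ge2$ and all large $k$, there is a $\nu$-uniform $g$-acyclic hypergraph on $k$ vertices with $\Omega(k^{1+1/(g-1)})$ hyperedges. For $g=3$ there is one with $k^{2-o(1)}$ hyperedges.
\end{lemma}

\begin{proof}
Let $\Delta$ be the largest integer with $\nu(\nu\Delta)^{g-1}\le k/2$. Repeatedly add a hyperedge on $\nu$ vertices of degree less than $\Delta$, no two of which are joined by a chain of fewer than $g$ hyperedges. This keeps the hypergraph $g$-acyclic. Such chains reach at most $(\nu\Delta)^{g-1}$ vertices from any given vertex, so we can continue as long as at least $k/2$ vertices have degree less than $\Delta$. We end with at least $k\Delta/(2\nu)$ hyperedges.

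For $g=3$, fix a dimension $D$. For an integer $q$, let $S\subseteq\{1,\dots,q\}^D$ be a set of at least $q^{D-2}/D$ vectors of equal Euclidean norm. The vertices are $\{0,\dots,\nu-1\}\times\{1,\dots,\nu q\}^D$. For every $x\in\{1,\dots,q\}^D$ and $a\in S$, there is a hyperedge $\{(i,x+ia):0\le i<\nu\}$. Two vertices lie in at most one hyperedge, so the incidence graph has no $4$-cycle. A $6$-cycle would give three vertices with first coordinates $i<j<l$, and three distinct hyperedges whose directions satisfy $(j-i)a+(l-j)b=(l-i)c$. Strict convexity forces $a=b=c$, and then the hyperedges coincide. Taking $q$ as large as possible and padding with isolated vertices, we get $\Omega_{\nu,D}(k^{2-2/D})$ hyperedges, for every $D$.
\end{proof}

\begin{theorem}\label{thm:lower}
For every fixed $\alpha\ge1$ we have $N(k,\alpha)=\Omega(k^{1+1/\lfloor\alpha\rfloor})$. If $\alpha<3$, then $N(k,\alpha)\ge k^{2-o(1)}$.
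\end{theorem}

\begin{proof}
Let $g=\lfloor\alpha\rfloor+1$, and choose $\gamma>0$ with $\alpha(2+\gamma)<2g$. Apply Lemma~\ref{lem:gadget} with $C=\lceil2g/\gamma\rceil$, and let $\nu=|V(\Gamma)|$. Take any $\nu$-uniform $g$-acyclic hypergraph on $T$. For each hyperedge $e$, create a copy $\Gamma_e$ of $\Gamma$ with edge weights $\gamma/\ell$, and match its vertices to the terminals of $e$ by edges of weight $1$. These $5\nu/2$ edges form the {\em gadget} of $e$, and $G$ is the union of all gadgets. Any two terminals are at distance at least $2$. For $z,z'\in e$, write $d_e(z,z')$ for the unweighted distance between their partners in $\Gamma_e$.

We use the following property.
\begin{itemize}
\item[$(*)$] Let $z_0,\dots,z_b$ be distinct terminals, $1\le b<g$. If $z_0,z_b\in e$, and $z_{i-1},z_i\in e_i$ for $1\le i\le b$, then $e_i=e$ for all $i$.
\end{itemize}
Indeed, the closed walk $z_0,e_1,z_1,\dots,e_b,z_b,e,z_0$ has length at most $2g$, so it spans a tree in the incidence graph. It visits each $z_i$ once, so it leaves $z_i$ along the edge by which it arrived.

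If $z,z'\in e$ and $d(z,z')<2g$, then applying $(*)$ to the terminals on a shortest $z$--$z'$ path shows that this path stays in the gadget of $e$. Therefore
\begin{equation}\label{eq:close}
z,z'\in e\ \text{ and }\ d(z,z')<2g\quad\Longrightarrow\quad d_e(z,z')\le C\ell~.
\end{equation}

Let $H$ be a minor of distortion $\alpha$. The branch set of a non-terminal lies within a single copy of $\Gamma$. Suppose that some $\Gamma_e$ contains no such branch set. Define a graph $X$ on $e$, in which $z,z'$ are adjacent if $d_e(z,z')\le C\ell$ and an edge of the gadget of $e$ joins their branch sets. Then $X$ has at most $3\nu$ edges. By Lemma~\ref{lem:gadget}, some $u,v\in e$ with $d_e(u,v)=\ell$ are not joined by at most $g$ edges of $X$.

We have $d_H(u,v)\le\alpha(2+\gamma)<2g$. Let $u=z_0,\dots,z_b=v$ be the terminals on a shortest $u$--$v$ path in $H$. Since $\sum_id(z_{i-1},z_i)<2g$, we get $b<g$. The part of this path from $z_{i-1}$ to $z_i$ lifts to a simple $z_{i-1}$--$z_i$ path of $G$ that visits exactly the corresponding branch sets. The lifted path has no terminal in its interior, so it lies in the gadget of one hyperedge $e_i$. By $(*)$, $e_i=e$. As $\Gamma_e$ meets no branch set of a non-terminal, the lifted path passes directly from the branch set of $z_{i-1}$ to that of $z_i$. With \eqref{eq:close}, this shows that $z_0,\dots,z_b$ is a path in $X$, a contradiction.

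Thus $H$ has at least one non-terminal per hyperedge, and Lemma~\ref{lem:hyper} completes the proof.
\end{proof}

\section{A Construction of Pivot Forests}\label{sec:forests}

We start with two conventions, which also apply in Section~\ref{sec:rank}. First, we freely subdivide edges of $G$, so a path can be cut at any point. This is harmless. Given a subgraph of the subdivision, keep only the original edges that it contains entirely. Its distances between original vertices do not change, and its cycle rank does not grow.

Second, we give the edges secondary weights such that distinct edge sets have distinct totals. When an edge is subdivided, we split its secondary weight generically, which maintains this property. The {\em canonical path} from a vertex $u$ to a vertex or a set $A$ is the shortest such path of least secondary weight. By uniqueness:
\begin{itemize}
\item[(C1)] Subpaths of canonical paths are canonical. In particular, two canonical paths that share two vertices share the whole subpath between them.
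\item[(C2)] If $x$ lies on the canonical path from $u$ to $A$, then the rest of this path is the canonical path from $x$ to $A$.
\end{itemize}

\begin{definition}
A {\em request} is a pair $(U,A)$ of vertex sets, whose members are called {\em sources} and {\em roots} respectively. Its {\em depth} is $\max_{u\in U}d(u,A)$. A subgraph $H$ {\em serves it with error $\tau$} if $d_H(u,A)\le d(u,A)+\tau$ for every $u\in U$. Similarly, $H$ serves a collection of pairs with error $\tau$ if $d_H(x,y)\le d(x,y)+\tau$ for each of its pairs $(x,y)$.
\end{definition}

A single request is served exactly by a forest. Note that a request does not specify which root a source has to reach.

Fix $p\ge16$, $0<\epsilon\le1$ and $R>0$. Our parameters are
\[F=\lceil\log_{3/2}\log p\rceil~,\qquad K=\lceil400F/\epsilon\rceil~,\qquad Q=(3K)^{F+3}~,\]
and for $0\le i\le F$,
\[r_i=R\cdot K^{i-F}~,\qquad M_i=(3K)^3\cdot2^{(3/2)^i}~.\]
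They satisfy $M_F\ge p$, $M_0=54K^3$ and $M_{i-1}=3KM_i^{2/3}$.

\begin{definition}
The {\em position} of an ordered pair $(x,y)$ is $x$. A multiset $\cD$ of ordered pairs is {\em $i$-sparse} if each of its pairs is at distance at most $r_i$, and every sub-multiset whose positions are pairwise within distance $10r_i$ has at most $M_i$ members.
\end{definition}

Let $\cD_F$ be a set of $m\le p$ pairs at distance at most $R$. It is $F$-sparse. For $i=F,\dots,1$, we obtain from $\cD_i$ a request $(U_i,A_i)$ and a multiset $\cD_{i-1}$ as follows.
\begin{enumerate}
\item Cut the canonical path of each pair of $\cD_i$ into $K$ {\em parts} of equal length, and view each part as an ordered pair. A part is {\em heavy} if more than $KM_i^{2/3}$ parts have their position within distance $10r_{i-1}$ of its own. Otherwise it is {\em light}.
\item Let $A_i$ be a maximal set of positions of heavy parts whose pairwise distances exceed $20r_{i-1}$. The {\em bunch} of $a\in A_i$ is $B_i(a)=\{b\in A_i\setminus\{a\}:d(a,b)\le2r_i\}$.
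\item For each pair of $\cD_i$ that has a heavy part, put in $U_i$ the start of its first heavy part and the end of its last heavy part.
\item For each $a\in A_i$ and $b\in B_i(a)$, cut the canonical $a$--$b$ path into $\lceil d(a,b)/r_{i-1}\rceil\le2K$ {\em links} of equal length, again viewed as ordered pairs. Let $\cD_{i-1}$ consist of all the links and all the light parts.
\end{enumerate}
Parts have length at most $r_{i-1}$, so by the maximality of $A_i$, the depth of $(U_i,A_i)$ is at most $21r_{i-1}$. Requests with no sources are discarded.

\begin{lemma}\label{lem:sparse}
If $\cD_i$ is $i$-sparse, then $\cD_{i-1}$ is $(i-1)$-sparse and $|\cD_{i-1}|\le3K|\cD_i|$.
\end{lemma}

\begin{proof}
Write $M=M_i$. The balls of radius $10r_{i-1}$ around the vertices of $A_i$ are disjoint, and each contains the positions of more than $KM^{2/3}$ parts. Hence $|A_i|\le|\cD_i|/M^{2/3}$.

Fix a vertex $v$, and consider those balls whose center is within distance $3r_i$ of $v$. The parts positioned in them come from pairs of $\cD_i$ positioned within distance $4r_i+10r_{i-1}\le5r_i$ of $v$. There are at most $M$ such pairs, and they have at most $KM$ parts. Therefore
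\begin{equation}\label{eq:bunch}
|\{a\in A_i:d(v,a)\le3r_i\}|\le M^{1/3}~.
\end{equation}
In particular, every bunch has at most $M^{1/3}$ members. So there are at most $2KM^{1/3}|A_i|\le2K|\cD_i|$ links, and at most $K|\cD_i|$ light parts.

All pairs of $\cD_{i-1}$ are at distance at most $r_{i-1}$. Take a sub-multiset whose positions are pairwise within distance $10r_{i-1}$, and let $v$ be one of these positions. By the definition of light, it has at most $KM^{2/3}$ light parts. Each of its links comes from a path that starts at some $a\in A_i$ with $d(v,a)\le2r_i+10r_{i-1}\le3r_i$. By \eqref{eq:bunch}, it has at most $M^{1/3}\cdot M^{1/3}\cdot2K$ links. The total is at most $3KM^{2/3}=M_{i-1}$.
\end{proof}

The next lemma is our counterpart of the jumping lemma of \cite{NS22}. It holds no matter which roots the sources reach.

\begin{lemma}\label{lem:jump}
Suppose that $H$ serves $(U_i,A_i)$ with error $r_{i-1}$, and serves $\cD_{i-1}$ with error $\theta r_{i-1}$, where $\theta\ge0$. Then $H$ serves $\cD_i$ with error $\theta'r_i$, where
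\[\theta'+2=\left(1+\frac{44}{K}\right)(\theta+2)~.\]
\end{lemma}

\begin{proof}
Let $(u,v)\in\cD_i$. If all its parts are light, then following them gives error at most $K\theta r_{i-1}=\theta r_i\le\theta'r_i$.

Otherwise, let $x$ and $y$ be the vertices that $(u,v)$ put in $U_i$, and let $j\le K$ be the number of parts between them. There are $a,b\in A_i$ with $d_H(x,a)\le22r_{i-1}$ and $d_H(y,b)\le22r_{i-1}$. Then
\[d(a,b)\le d(x,y)+44r_{i-1}\le(j+44)r_{i-1}\le2r_i~.\]
So either $a=b$, or $b\in B_i(a)$ and the $a$--$b$ path was cut into at most $j+44$ links. Consider the walk
\[u\rightarrow x\rightarrow a\rightarrow b\rightarrow y\rightarrow v\]
in $H$, where the first and last arrows follow light parts and the middle arrow follows links. It uses at most $(K-j)+(j+44)$ pairs of $\cD_{i-1}$. Hence
\begin{align*}
d_H(u,v)&\le d(u,x)+d(a,b)+d(y,v)+44r_{i-1}+(K+44)\theta r_{i-1}\\
&\le d(u,v)+\big(88+(K+44)\theta\big)r_{i-1}=d(u,v)+\theta'r_i~.\qedhere
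\end{align*}
\end{proof}

\begin{theorem}\label{thm:forests}
For any $m\le p$ pairs at distance at most $R$, there is a list of at most $Q$ requests with the following properties.
\begin{enumerate}
\item Each request has depth at most $R$ and at most $Qm$ sources.
\item Every subgraph that serves all the requests with error $R/Q$ serves the pairs with error $\epsilon R/2$.
\end{enumerate}
\end{theorem}

\begin{proof}
Run the construction above. By Lemma~\ref{lem:sparse}, $\cD_0$ is $0$-sparse. So for each of its pairs, fewer than $M_0$ others have their position within distance $5r_0$ of its own. Greedily color $\cD_0$ with $M_0$ colors, so that pairs of the same color have positions more than $5r_0$ apart. Each color class defines a request, whose roots are the first vertices of its pairs and whose sources are the second vertices. Our list consists of these requests and of $(U_1,A_1),\dots,(U_F,A_F)$. It has at most $F+54K^3\le Q$ members. Item 1 follows from $21r_{i-1}\le R$, $|U_i|\le2|\cD_i|$ and $|\cD_i|\le(3K)^{F-i}m$.

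Let $H$ serve the list with error $R/Q\le r_0/K$, and let $(x,y)\in\cD_0$. In $H$, the source $y$ is within distance $d(x,y)+r_0/K\le2r_0$ of some root of its class. All roots of this class other than $x$ are more than $4r_0$ away from $y$, so this root is $x$. Thus $H$ serves $\cD_0$ with error $r_0/K$. Applying Lemma~\ref{lem:jump} for $i=1,\dots,F$, we find that $H$ serves $\cD_F$ with error $\theta R$, where
\[\theta=\left(2+\frac1K\right)\left(1+\frac{44}{K}\right)^F-2\le\left(2+\frac{\epsilon}{400}\right)e^{0.11\epsilon}-2\le\frac\epsilon2~.\qedhere\]
\end{proof}

\section{Cycle Rank Analysis}\label{sec:rank}

We now serve many requests, of many different depths, in one subgraph of small cycle rank. All subgraphs in this section contain every vertex of $G$.

\subsection{Inserting a Single Forest}

\begin{definition}
Let $\delta>0$ and $W\ge1$. A {\em $(\delta,W)$-cover} of a subgraph $H$ is a family of subgraphs of $H$, called {\em pieces}, that together contain all the edges of $H$. There are two kinds of pieces.
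\begin{enumerate}
\item A {\em segment} is a canonical path of length at most $\delta$, possibly a single vertex. Its {\em price} is $1$.
\item The {\em cells} are connected and pairwise vertex-disjoint, and the total weight of all of them together is at most $\delta$. The price of each is $W$.
\end{enumerate}
A vertex is {\em covered} if it lies in some piece.
\end{definition}

A cell may be complicated, so a new path will enter it once and leave it once. This breaks the path in two, and creates an additional segment for later insertions. The higher price of cells keeps the number of such breaks small.

\begin{lemma}[Insertion Lemma]\label{lem:insert}
Let $L\ge1$ be an integer, and suppose that $H$ has a $(\delta,W)$-cover of total price at most $2^{L-1}$. Let $(U,A)$ be a request of finite depth whose sources are covered. Then there are a subgraph $H'\supseteq H$ and a set of {\em marked} pieces, of total price $\Pi$, such that:
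\begin{enumerate}
\item $H'$ serves $(U,A)$ with error $3L\delta$.
\item $\mu(H')\le\mu(H)+2\Pi$.
\item $H'$ is obtained from $H$ by adding at most $|U|+2\Pi/W$ canonical paths, of total length at most $\sum_{u\in U}d(u,A)$.
\item Every added path and every marked piece is connected in $H'$ to a vertex of $U$.
\end{enumerate}
\end{lemma}

\begin{proof}
The cover stays fixed throughout the proof. For $u\in U$, let $P_u$ be the canonical path from $u$ to $A$. The {\em route} of $u$ is the following subsequence of $P_u$, which starts at $u$ and ends in $A$. If the current vertex lies in a cell that contains a later vertex of $P_u$, we {\em skip} to the last such vertex. Otherwise we {\em step} to the next vertex of $P_u$. A route makes at most one skip in each cell.

For a vertex set $Y\supseteq A$, the {\em $Y$-prefix} of $u$ is its route up to the first vertex in $Y$. Let $c(u,Y)$ be the total price of the pieces that contain a non-final vertex of this prefix. Since $u$ is covered, $c(u,Y)\ge1$ if $u\notin Y$, and $c(u,Y)=0$ otherwise. To {\em buy} a prefix means to add the edges of all its steps to the subgraph.

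We maintain a set $Y$, consisting of $A$ and the vertices of all marked pieces. There are $L$ phases. Let $Y_j$ be the value of $Y$ after phase $j$, with $Y_0=A$. In phase $j$, as long as some $u\in U$ has $c(u,Y)>2^{L-1-j}$, we buy the $Y_{j-1}$-prefix of $u$, and mark the pieces counted in $c(u,Y)$. This puts $u$ in $Y$, so each source is chosen at most once overall. For every $0\le j\le L$ we have
\begin{equation}\label{eq:inv}
c(u,Y_j)\le2^{L-1-j}\qquad\text{for all }u\in U~.
\end{equation}
For $j=0$ this is the bound on the total price, and for $j\ge1$ it is the stopping rule.

Define the {\em cost} of the above purchase as $c(u,Y_{j-1})$. By \eqref{eq:inv}, it is at most $2^{L-j}<2c(u,Y)$. The pieces counted in $c(u,Y)$ contain a vertex outside $Y$, so they were not marked before. Hence the total cost of all purchases is at most $2\Pi$. Also, since $Y\supseteq Y_{j-1}$, each piece marked in a purchase meets the bought prefix.

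\medskip\noindent{\bf Item 1.} We show by induction that $d_{H'}(z,A)\le d(z,A)+3j\delta$ for every $z\in Y_j$. This is clear for $j=0$. Let $z$ lie in a piece marked in phase $j$. This piece contains a vertex $x$ of a bought prefix that ends at some $y\in Y_{j-1}$. We have $d(z,x)\le d_H(z,x)\le\delta$. The skips of the prefix can be realized inside distinct cells, so $d_{H'}(x,y)\le d(x,y)+\delta$. Finally, $d(x,y)+d(y,A)=d(x,A)\le d(z,A)+\delta$. Therefore
\[d_{H'}(z,A)\le\delta+\big(d(x,y)+\delta\big)+\big(d(y,A)+3(j-1)\delta\big)\le d(z,A)+3j\delta~.\]
By \eqref{eq:inv}, $c(u,Y_L)<1$ for every source $u$, so $U\subseteq Y_L$.

\medskip\noindent{\bf Item 2.} Consider a bought prefix of a source $u$. Suppose that it steps from a covered vertex $x$ along an edge that is not in $H$. The {\em ear} at $x$ is the subpath of $P_u$ from $x$ to the next vertex that is covered or in $A$. The prefix starts at a covered vertex, ends at a vertex that is covered or in $A$, and skips only between covered vertices. Moreover, uncovered vertices are isolated in $H$. So the edges of the prefix that are not in $H$ are exactly the edges of its ears.

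If there is an ear at $x$, then $x$ is the last vertex of $P_u$ in every piece that contains $x$. For a cell, this holds because the route did not skip from $x$. For a segment, a later common vertex would imply by (C1) that the next edge of $P_u$ is in the segment, and thus in $H$. Hence different ears of the prefix start in different pieces, and their number is at most the cost of the purchase. In total there are at most $2\Pi$ ears.

Add the ears to $H$ one at a time. If an interior vertex of an ear is no longer isolated, then it is an interior vertex of an earlier ear, and by (C2) the two ears coincide from there on. So the new edges of each ear form a path whose interior vertices were isolated. Adding such a path increases the cycle rank by at most one.

\medskip\noindent{\bf Items 3 and 4.} The steps of a prefix with $h$ skips form at most $h+1$ disjoint subpaths of $P_u$. The skips are made in distinct cells, so the purchase costs at least $hW$. Summing over the at most $|U|$ purchases gives Item 3. Since pieces are connected, all the vertices of a bought prefix, and all the pieces that meet it, are connected in $H'$ to its source. This gives Item 4.
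\end{proof}

\subsection{Combining the Distance Scales}

\begin{theorem}\label{thm:main}
Let $G$ be an undirected graph with positive edge weights, let $0<\epsilon\le1$ and $p\ge16$, and let $\cP$ be a set of at most $p$ pairs of vertices. Then $G$ has a subgraph $H$ with the following properties.
\begin{enumerate}
\item $d_H(u,v)\le(1+\epsilon)d_G(u,v)$ for every $(u,v)\in\cP$.
\item $\mu(H)\le p\cdot\left(\frac{\log\log p}{\epsilon}\right)^{O(\log\log p)}$.
\end{enumerate}
\end{theorem}

\begin{proof}
We may ignore pairs at distance $0$ or $\infty$. For an integer $s$, let $\cP_s$ be the set of pairs with distance in $(2^{s-1},2^s]$. Apply Theorem~\ref{thm:forests} to each nonempty $\cP_s$, with $R=2^s$ and with the same $p$ and $\epsilon$. This gives at most $Q$ requests {\em of scale $s$}. We regard sources of different requests as different sources, even if they are the same vertex. Their total number is at most $S=Q^2p$. Let $L$ be the least positive integer with $2^L\ge36QLS$, and set
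\[W=4QL~,\qquad\delta_s=\frac{2^s}{3QL}~.\]

\medskip\noindent{\bf Construction.} Start with no edges, and process the requests in order of increasing scale. Let $H_s$ be the subgraph after all the requests of scale at most $s$ have been processed. To process a request $(U,A)$ of scale $s$, do the following.
\begin{enumerate}
\item Create a single-vertex segment for each source.
\item Apply Lemma~\ref{lem:insert} with $\delta=\delta_s$. The cells are the components of $H_{s-L}$ that contain an edge. The segments are those created so far at scales $s-L+1,\dots,s$.
\item Cut each added path into as few segments of length at most $\delta_s$ as possible.
\end{enumerate}
In step 2, every edge of the current subgraph lies in a piece, and every segment has length at most $\delta_s$. By Item 3 of Lemma~\ref{lem:insert}, the total weight of $H_{s-L}$ is at most $S\cdot2^{s-L}\le\delta_s$. So the pieces form a $(\delta_s,W)$-cover. We verify the bound on their total price below.

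\medskip\noindent{\bf Counting the marks.} Consider the run just before an application of Lemma~\ref{lem:insert}, or at its end, and assume that all earlier applications were valid. Let $\sigma$ be the number of segments created so far, and let $\Pi^*$ be the sum of $\Pi$ over the applications so far. Any $L$ consecutive scales have at most $QL$ requests. So each segment has been marked at most $QL$ times.

To count the marks on cells, order the sources by the time at which their requests are processed, breaking ties arbitrarily. By Item 4, a cell used at scale $s$ contains a source of scale at most $s-L$. Call the last such source the {\em owner} of the cell. Distinct cells of one scale have distinct owners. Suppose that a cell owned by $u$ is marked at scale $s$. By Item 4, $u$ is connected in $H_s$ to a source of scale $s$, and that source comes after $u$. Hence $u$ owns no cell at any scale $s'\ge s+L$. It follows that cells owned by $u$ are marked at most $QL$ times in all. Thus
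\begin{equation}\label{eq:marks}
\Pi^*\le QL\cdot\sigma+W\cdot QLS~.
\end{equation}

\medskip\noindent{\bf Counting the segments.} By Item 3, a request $(U,A)$ of scale $s$ creates at most
\[|U|+\left(|U|+\frac{2\Pi}{W}\right)+\frac{|U|\cdot2^s}{\delta_s}\le5QL|U|+\frac{2\Pi}{W}\]
segments. Summing over the requests and using \eqref{eq:marks}, we get
\[\sigma\le5QLS+\frac{2\Pi^*}{W}\le7QLS+\frac\sigma2~.\]
So $\sigma\le14QLS$, and $\Pi^*\le18Q^2L^2S$. There are at most $S$ cells at any time, so the total price of the current cover is at most $\sigma+WS\le18QLS\le2^{L-1}$. The next application of Lemma~\ref{lem:insert} is therefore valid, and by induction all of them are.

\medskip\noindent{\bf Stretch and cycle rank.} Let $H$ be the final subgraph. It serves each request of scale $s$ with error $3L\delta_s=2^s/Q$. By Theorem~\ref{thm:forests}, it serves $\cP_s$ with error $\epsilon2^{s-1}$, which gives stretch $1+\epsilon$. By Item 2,
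\[\mu(H)\le2\Pi^*\le36Q^4L^2\cdot p~.\]
Since $Q=(\frac{\log\log p}{\epsilon})^{O(\log\log p)}$ and $L=O(\log Q+\log p)$, the theorem follows.
\end{proof}

\section{A Construction of Minors}\label{sec:minors}

A subgraph of small cycle rank can be turned into a small minor with no further distortion.

\begin{lemma}\label{lem:suppress}
Every weighted graph $H$ with $k$ terminals has a minor of distortion $1$ with at most $2(\mu(H)+k)$ non-terminals and at most $3(\mu(H)+k)$ edges.
\end{lemma}

\begin{proof}
Apply the following operations as long as possible. Delete a non-terminal of degree at most $1$. Replace a non-terminal of degree $2$ by one edge, whose weight is the sum of its two edges, and if this creates parallel edges, keep a shortest one. These operations preserve the terminal distances and do not increase the cycle rank. Suppose that $x$ non-terminals and $y$ edges remain. Every non-terminal has degree at least $3$, so $3x\le2y$. Also, $y\le\mu(H)+x+k$. The two bounds follow.
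\end{proof}

Let $m_t(k)$ be the maximum number of edges in a $k$-vertex graph with no cycle of at most $2t$ edges. We use the greedy spanner theorem \cite{ADDJS93}: every weighted graph on $k$ vertices has a subgraph with at most $m_t(k)=O(k^{1+1/t})$ edges, in which all distances grow by a factor of at most $2t-1$.

\begin{theorem}\label{thm:minor}
Let $t\ge1$ be an integer and let $0<\epsilon\le1$. Every undirected graph with positive edge weights and $k\ge16$ terminals has a minor with distortion $(2t-1)(1+\epsilon)$, whose number of vertices and edges is at most
\[m_t(k)\cdot\left(\frac{\log\log k}{\epsilon}\right)^{O(\log\log k)}~.\]
Conversely, there is a graph with $k$ terminals such that every minor of it with distortion less than $2t+1$ has at least $m_t(k)/2$ edges.
\end{theorem}

\begin{proof}
Form the graph on $T$ that joins every two terminals $u,v$ at finite distance by an edge of weight $d(u,v)$. Let $\cP$ be the edge set of its greedy $(2t-1)$-spanner. Apply Theorem~\ref{thm:main} to $G$ and $\cP$, with $p=\max\{16,m_t(k)\}\le k^2$. In the resulting subgraph, all terminal distances grow by a factor of at most $(2t-1)(1+\epsilon)$. Now apply Lemma~\ref{lem:suppress}, and note that $m_t(k)\ge k-1$.

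For the converse, take a graph that attains $m_t(k)$, and a bipartite subgraph of it with at least half of the edges. This subgraph has girth at least $2t+2$. Give it unit weights and make every vertex a terminal. A minor that does not shrink distances is then a spanning subgraph with weights at least $1$. If it omits an edge, the ends of this edge are at distance at least $2t+1$.
\end{proof}

\subsection{Special Cases}

\noindent{\bf Distortion between 1 and 3.} Take $t=1$. For fixed $\epsilon$, Theorem~\ref{thm:minor} gives distortion $1+\epsilon$ with $k^2(\log k)^{O(\log\log\log k)}$ vertices and edges. With Theorem~\ref{thm:lower}, this shows that $N(k,\alpha)=k^{2\pm o(1)}$ for every fixed $1<\alpha<3$.

\medskip\noindent{\bf Constant Distortion.} For fixed $\alpha>1$, let $t=\lceil(\alpha-1)/2\rceil$, which is the largest integer with $2t-1<\alpha$. Choose $\epsilon$ so that $(2t-1)(1+\epsilon)\le\alpha$. Theorems~\ref{thm:lower} and~\ref{thm:minor} give
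\[\Omega\left(k^{1+1/\lfloor\alpha\rfloor}\right)\le N(k,\alpha)\le k^{1+1/\lceil(\alpha-1)/2\rceil+o(1)}~,\]
so $N(k,\alpha)=k^{1+\Theta(1/\alpha)}$.

\medskip\noindent{\bf Total Size.} For fixed $2t-1<\alpha<2t+1$, Theorem~\ref{thm:minor} shows that the worst-case number of vertices and edges needed is $m_t(k)\cdot k^{\pm o(1)}$. This equals $k^{1+1/t\pm o(1)}$ for $t\in\{1,2,3,5\}$, where it is known that $m_t(k)=\Theta(k^{1+1/t})$ (see \cite{TZ01}). Under Erd\H{o}s' girth conjecture, the same holds for all $t$.

\medskip\noindent{\bf Pairwise Preservers.} The exact preservers of \cite{CE06} for undirected weighted $n$-vertex graphs have linear size for $p=O(\sqrt n)$ pairs. For fixed $\epsilon$, Theorem~\ref{thm:main} gives $(1+\epsilon)$-preservers with $n+o(n)$ edges for up to $n/(\log n)^{c\log\log\log n}$ pairs, where $c$ is a sufficiently large constant.

\end{document}
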